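\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mod}{\mathfrak M_\star}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness of the Binary Perceptron below Capacity\\ by Reduction from Single-Index Models}
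\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $\alpha N\times N$ Gaussian matrix $A$, the binary perceptron is the task of finding $x\in\{\pm1\}^N$ with $Ax\ge0$. Solutions exist up to density $\alpha_\star\approx0.833$, but no known efficient algorithm gets close to it. Existing lower bounds cover only restricted classes, such as online and Lipschitz algorithms. This has motivated the study of methods outside those classes, most recently the iterated linear programs of Zhang and Li.

We give a reduction that applies to every algorithm. (1)~If the perceptron can be solved in subexponential time at densities arbitrarily close to $\alpha_\star$, then an explicit noisy single-index model can be learned in subexponential time strictly below its spectral threshold. (2)~Under the conjecture that such learning takes exponential time, there is therefore a $\delta>0$ such that, at densities in $(\alpha_\star-\delta,\alpha_\star)$, solutions exist with high probability but algorithms running in time $e^{\delta N}$ find one with probability less than $e^{-\delta N}$. (3)~We support the conjecture by a low-degree lower bound at degree linear in $N$.

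The reduction plants a solution of the TAP equations and hides the unknown vector in the fluctuations around it. The capacity is exactly the density at which this construction loses no exponential factor against a Gaussian matrix. We use the computer-verified numerical inputs of the capacity theorem.
\end{abstract}

\section{Introduction}

\subsection{The binary perceptron}

Let $A\in\R^{M\times N}$ have independent $N(0,1/N)$ entries, with $M=\lfloor\alpha N\rfloor$. A \emph{solution} of the binary perceptron at zero margin is a vector $x\in\{\pm1\}^N$ with $Ax\ge0$. Krauth and M\'ezard~\cite{KM} predicted that solutions exist up to an explicit density $\alpha_\star\approx0.833$, the \emph{capacity}. The lower bound~\cite{DS,NS} and the upper bound~\cite{Huang} were proved subject to numerical conditions, and Shmalo~\cite{Shmalo} gave a computer-assisted verification of those conditions.

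Efficient algorithms stop much earlier. Guarantees at small density~\cite{KR,ALS,LSZ} were raised to $0.327$ by Jo and Lee~\cite{JL}. Zhang and Li~\cite{ZL} derived the state evolution of iterated linear programming and found numerical evidence that it reaches $0.60$. Message-passing heuristics reach about $0.74$ in experiments~\cite{BZ}. Is the remaining gap intrinsic, or could some algorithm find solutions at every density at which they exist?

\subsection{Algorithmic barriers and reductions}

The known barriers each concern one class of algorithms. Online algorithms fail above $0.367$~\cite{JL}. The threshold of Lipschitz algorithms is described by a stochastic control problem~\cite{HSS}. Stable algorithms cannot reliably locate isolated solutions~\cite{GHLS}, and they face an overlap-gap barrier in the symmetric model~\cite{GKPX}. One reason Zhang and Li give for studying linear programming is that it is neither online nor Lipschitz.

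An unconditional lower bound for all efficient algorithms would separate $\mathsf P$ from $\mathsf{NP}$, so the natural tool is a reduction. The closest result is due to Vafa and Vaikuntanathan~\cite{VV}. They base the hardness of the \emph{symmetric} perceptron on worst-case lattice problems when $N$ is polynomially larger than $M$, and they leave open both the regime $M=\Theta(N)$ and the asymmetric model. We treat the asymmetric model with $M=\Theta(N)$, starting from an average-case learning problem instead of a lattice problem. There are three contributions.

\paragraph{1. A reduction from learning to search.}
Any solver for the perceptron near capacity can be used to learn a single-index model below its spectral threshold (Theorem~\ref{thm:reduction}). The solver is a black box, and its guarantee concerns only Gaussian matrices with no planted structure.

\paragraph{2. A hard satisfiable phase.}
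If that learning problem takes exponential time, then so does the perceptron on an interval of densities below capacity (Theorem~\ref{thm:hard}). This covers linear and semidefinite programming with any number of rounds and any rounding rule, as well as branch and bound. To our knowledge, it is the first reduction-based hardness result for finding solutions of the asymmetric perceptron in its satisfiable phase.

\paragraph{3. Evidence for the assumption.}
The learning problem has a bounded low-degree likelihood ratio up to degree $cN$ (Proposition~\ref{prop:lowdeg}).

\subsection{The source problem}\label{sec:source}

\begin{definition}\label{def:sim}
A \emph{single-index model} is specified by a ratio $\beta>0$, a real random variable $W$, and a channel that produces a label $Y$ from $Z\sim N(0,1)$. Draw $w_1,\dots,w_N$ i.i.d.\ as $W$, and then independent signs $x^\circ_j$ with means $\tanh w_j$. Put
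\[
 u=\frac{x^\circ-\tanh w}{\|x^\circ-\tanh w\|}.
\]
The learner sees $w$ and $\lfloor\beta N\rfloor$ independent samples $(g_i,y_i)$, where $g_i\sim N(0,I_N)$ and $y_i$ is the output of the channel on $\ip{g_i}{u}$. The goal is to recover $x^\circ$. In the \emph{null version}, the labels have the same law but are independent of everything else.

The model is \emph{subcritical} if $(Z,Y)$ has finite $\chi^2$-divergence from the product of its marginals, $\E[Z\mid Y]=0$, and
\begin{equation}\label{eq:KS}
 \beta\;\E\bigl[\E[Z^2-1\mid Y]^2\bigr]\;\frac{\E\sech^4W}{(\E\sech^2W)^2}<1.
\end{equation}
\end{definition}

For $W=0$, this is a generalized linear model with a uniform sign vector as its signal. In that case~\eqref{eq:KS} says that the sample size is below the threshold of spectral methods and approximate message passing~\cite{MM,BKMMZ}. A nonzero $W$ provides coordinatewise side information, as in~\cite{CMW}, and the last factor in~\eqref{eq:KS} accounts for it. The $\chi^2$ condition excludes noiseless real-valued labels, which can be vulnerable to lattice reduction.

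Learning below this threshold is widely believed to be intractable~\cite{ZK,BKMMZ,DPLB}. We use the exponential-time form of this belief, for the task of exact recovery.

\begin{conjecture}\label{conj}
For every subcritical single-index model there is $c>0$ such that every randomized algorithm running in time $e^{cN}$ satisfies $\limsup_N\Pp(\text{it outputs }x^\circ)<1$.
\end{conjecture}

We need the conjecture for only one model. Let $q\approx0.564$ and $\psi\approx2.576$ be the order parameters at capacity (Fact~\ref{fact}). Write $\varphi$ and $\bar\Phi$ for the standard Gaussian density and upper tail, and set
\[
 \cE=\varphi/\bar\Phi,\qquad t(y)=-\frac{y}{\sqrt{1-q}},\qquad \ell(y)=t(y)-\cE(t(y)).
\]
Condition a standard Gaussian to exceed $t(y)$, and subtract its conditional mean $\cE(t(y))$. The result has density
\begin{equation}\label{eq:L}
 L_y(z)=\frac{\exp\bigl(-z\,\cE(t(y))-\cE(t(y))^2/2\bigr)}{\bar\Phi(t(y))}\,\1\{z\ge\ell(y)\}
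\end{equation}
with respect to $N(0,1)$. The model $\Mod$ has $W\sim N(0,\psi)$. On input $z$, its channel outputs a real label $y$ with density $p\,L_y(z)$ with respect to $N(0,q)$, and it outputs a blank label with the remaining probability. We fix a small constant $p>0$ and a constant $\alpha'>\alpha_\star$ close to $\alpha_\star$, and we take $\beta=\alpha'/p$ (Lemma~\ref{lem:subcritical}).

Thus about $\alpha'N$ samples have real labels. We call them \emph{labeled rows}. Given $u$, they are i.i.d., with $y\sim N(0,q)$ and with $g$ having density $L_y(\ip gu)$ with respect to $N(0,I_N)$.

\subsection{Main results}

A \emph{$\delta$-solver at density $\alpha$} is a randomized algorithm that, on a Gaussian $\lfloor\alpha N\rfloor\times N$ matrix, outputs with probability at least $e^{-\delta N}$ a sign vector violating at most $\delta N$ constraints. We count real arithmetic and the sampling of fixed one-dimensional laws at unit cost.

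\begin{theorem}[Reduction]\label{thm:reduction}
The model $\Mod$ is subcritical. For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for every fixed $\alpha\ge\alpha_\star-\delta$. There is an algorithm that makes at most $e^{\varepsilon N}$ steps and oracle calls and that, given any $\delta$-solver at density $\alpha$ as its oracle, recovers $x^\circ$ in $\Mod$ with probability $1-o(1)$. On the null version, it reports failure with probability $1-o(1)$.
\end{theorem}

The $o(1)$ terms are uniform in the oracle, and the oracle is called only in dimension $N$. Taking exhaustive search as the oracle shows that recovery in $\Mod$ is statistically possible. Conjecture~\ref{conj} is therefore a purely computational assumption for this model.

\begin{theorem}[Hard satisfiable phase]\label{thm:hard}
Assume Conjecture~\ref{conj} for $\Mod$. There is $\delta>0$ such that, for every $\alpha\ge\alpha_\star-\delta$, every randomized algorithm running in time $e^{\delta N}$, and all large $N$,
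\[
 \Pp\bigl(\text{the output violates at most $\delta N$ constraints}\bigr)<e^{-\delta N}.
\]
In particular, for $\alpha\in(\alpha_\star-\delta,\alpha_\star)$, solutions exist with high probability and finding one takes exponential time.
\end{theorem}

For the last result, let $\mathbb L$ be the likelihood ratio of a single-index model against its null version. Let $\mathbb L^{\le D}$ be its orthogonal projection, under the null law, onto polynomials of degree at most $D$ in the vectors $g_i$. The coefficients of these polynomials may depend arbitrarily on $w$ and the labels.

\begin{proposition}[Low-degree bound]\label{prop:lowdeg}
For every subcritical model there is $c>0$ such that $\E_{\rm null}(\mathbb L^{\le cN})^2=O(1)$.
\end{proposition}

The low-degree heuristic~\cite{KWB} reads such a bound as predicting that no subexponential-time test distinguishes the two laws with vanishing error. A subexponential-time algorithm reaching the capacity would contradict this prediction for $\Mod$.

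These results have three limitations. First, Theorem~\ref{thm:hard} is conditional, and its assumption is stronger than the polynomial-time form of the conjecture. The low-degree bound is only evidence for it, since that heuristic has counterexamples in other models~\cite{BHJK}. Second, $\delta$ depends on the exponent in the conjecture, so we do not locate the algorithmic threshold. Third, Theorems~\ref{thm:reduction} and~\ref{thm:hard} use the computer-assisted Fact~\ref{fact}, part of which comes from the preprint~\cite{Shmalo}.

\subsection{Further related work}

\paragraph{Planting.}
Juels and Peinado~\cite{JP} compared planted and null laws to deduce the hardness of planted cliques from that of cliques in a random graph, which is the opposite direction from ours. Comparisons up to exponential factors underlie the transfer principle of~\cite{ACO}, and quiet planting was developed in~\cite{KZ}. Bandeira, Kunisky, and Wein~\cite{BKW} used a planted problem, supported by a low-degree bound, to show that \emph{certification} is hard in a null model.

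\paragraph{The TAP equations.}
Planting a TAP solution instead of a sign vector motivates the work of Ding and Sun~\cite{DS}, and Huang~\cite{Huang} made it rigorous by a Kac--Rice argument. Proposition~\ref{prop:plant} is a smoothed variant of Huang's comparison. We need an exponentially small exceptional probability and a law that the reduction can sample, so we prove it directly. The computation in Lemma~\ref{lem:typical} is Huang's first moment, restricted to atypical overlaps.

\paragraph{Amplification.}
Resampling part of an instance is an established way to boost success probabilities in planted problems~\cite{HiSh,NR}, and~\cite{DDNS} uses concentration of measure for a similar purpose. We use the reverse hypercontractive inequality of~\cite{MOS}.

\subsection{Organization and notation}

Section~\ref{sec:overview} outlines the argument and states the reduction, and Section~\ref{sec:prelim} collects the inputs. Sections~\ref{sec:plant} and~\ref{sec:typical} describe Gaussian instances and their solutions at capacity. Section~\ref{sec:embed} embeds the learning problem, and Section~\ref{sec:close} proves the two theorems. Appendix~\ref{app:lowdeg} proves Proposition~\ref{prop:lowdeg}.

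From now on $\alpha=\alpha_\star$ and $M=\lfloor\alpha N\rfloor$, unless stated otherwise, and $Q$ is the Gaussian law of $A$. Scalar functions act coordinatewise, and $z_-=\max\{-z,0\}$. We write $P_v$ for the orthogonal projection onto a vector $v$, $P_v^\perp=I-P_v$, and $\varphi_\eta$ for the density of $N(0,\eta^2I_{N+M})$. The constants $C,c>0$ and those in $O(\cdot)$ are absolute, unless a statement lets them depend on its parameters. For vectors, $O(\cdot)$ refers to the Euclidean norm. All parameters are fixed before $N$, which is then taken sufficiently large.

\section{Technical overview}\label{sec:overview}

\subsection{Why a solver finds the planted vector}

Suppose that a constraint holds with probability $p_0$ for each fixed sign vector. Plant a uniform $x$ by conditioning $A$ to be solved by it. For any solver $\cA$, Bayes' rule gives
\[
 \Pp_{\rm planted}\bigl(\cA(A)=x\bigr)=\frac{Q(\cA\text{ succeeds})}{2^Np_0^M}.
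\]
When the denominator is $e^{o(N)}$, the solver cannot avoid the planted vector, however it chooses among solutions. In the symmetric perceptron this happens at capacity. In our model the denominator is about $2^{0.167N}$ at capacity, so the identity is too weak. The loss arises because the solutions of a typical matrix share a nonzero barycenter, which this planting ignores.

\subsection{Planting the barycenter}

Let $\dot H\sim N(0,\psi)$ and $\hat H\sim N(0,q)$, and set
\[
 F(h)=\frac{\cE(t(h))}{\sqrt{1-q}},\qquad d=\alpha\,\E F'(\hat H).
\]
For a pair of \emph{fields} $H=(\dot h,\hat h)\in\R^N\times\R^M$, we always write $m=\tanh\dot h$ and $n=F(\hat h)$. The vector $m$ plays the role of the barycenter. The residual of the TAP equations is
\[
 R_A(H)=\bigl(\dot h+dm-A^\top n,\ \ \hat h+(1-q)n-Am\bigr).
\]
For $\eta>0$, define a probability law on matrices by
\begin{equation}\label{eq:QH}
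 Q_H(dA)=\frac{\varphi_\eta(R_A(H))}{Z_\eta(H)}\,Q(dA),\qquad Z_\eta(H)=\E_Q\,\varphi_\eta(R_A(H)).
\end{equation}
This is an explicit Gaussian law, so it can be sampled in polynomial time. Its density depends only on $Am$ and $A^\top n$. Hence
\begin{equation}\label{eq:block}
 \text{under $Q_H$, the block $P_n^\perp AP_m^\perp$ has its $Q$-law and is independent of $A-P_n^\perp AP_m^\perp$.}
\end{equation}

Let $\gamma=\dot\gamma\otimes\hat\gamma$, where $\dot\gamma=N(0,\psi I_N)$ and $\hat\gamma=N(0,qI_M)$. We show that the mixture of $Q_H$ over $H\sim\gamma$ dominates $Q$ up to a factor $e^{o(N)}$, outside an exponentially unlikely event. We then replace the block in~\eqref{eq:block} by labeled rows from $\Mod$. This makes $x^\circ$ an approximate solution.

The gain and the cost of this planting cancel. The likelihood of the matrix increases by $e^{N\Theta}$, while $x^\circ$ has prior probability $e^{-N\Theta}$ given $w$, for the same constant $\Theta$. The equality of these two exponents is the Krauth--M\'ezard equation for $\alpha_\star$. Moreover, the condition~\eqref{eq:KS} for $\Mod$ reduces to the de Almeida--Thouless condition at capacity.

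\subsection{The reduction in full}

Algorithm~\ref{alg} describes one trial. Step~3 is the embedding just outlined. Its added noise and small shift make it insensitive to small errors in the TAP equations. Steps~1 and~2 randomize the instance, so that a trial succeeds with probability $e^{-o(N)}$ on almost every input and not merely on average. The reduction runs many trials and tests their outputs on unused labeled rows.

In Step~1, $\omega$ is the law of an independent pair $(g,y)$, where $g\sim N(0,I_N)$ and $y$ has density proportional to $1+|y|$ with respect to $N(0,q)$. The rate $r'=O(\sigma^{1/4})$ is specified in Section~\ref{sec:close}.

\begin{algorithm}[ht]
\caption{One trial}\label{alg}
\textbf{Input:} the vector $w$, $M$ labeled rows $(g_i,y_i)$, a solver $\cA$, and parameters $\sigma,\eta$.
\begin{enumerate}[leftmargin=1.8em,itemsep=.15em]
\item Replace each row independently, with probability $r'$, by a sample from $\omega$.
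\item Put each $j\in[N]$ in a set $I$ independently with probability $\sigma^5$. Let $\dot h_j=w_j$ for $j\notin I$, and draw fresh $\dot h_j\sim N(0,\psi)$ for $j\in I$.
\item Set $\hat h=y-\sqrt\sigma\,\1$ and $H=(\dot h,\hat h)$. Let $G$ have rows $g_i$. Draw independent $A'\sim Q$ and $A''\sim Q_H$, and form
\[
 B=\sqrt{1-\sigma^2}\,\frac G{\sqrt N}+\sigma A',\qquad
 A=P_n^\perp BP_m^\perp+\bigl(A''-P_n^\perp A''P_m^\perp\bigr).
\]
Run $\cA$ on $A$.
\item Replace the coordinates in $I$ of its answer by uniform signs, and output the result.
\end{enumerate}
\end{algorithm}

\section{Preliminaries}\label{sec:prelim}

\subsection{The constants at capacity}

Let $K=\{\E[(\dot H,\tanh\dot H)\Lambda]:|\Lambda|\le1\}$. This is a compact convex subset of $\R^2$ with support function $b\mapsto\E|b_1\dot H+b_2\tanh\dot H|$. It contains $a_\star=(\psi(1-q),q)$. Since $(\E|\tanh\dot H|)^2<\E\tanh^2\dot H$, which equals $q$ by Fact~\ref{fact}(i) below, the function $\varrho(a)=\sqrt{1-a_2^2/q}$ is bounded away from zero on $K$. For $b\in\R^2$ and $s\in\R$, define
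\begin{align*}
 S(a;b,s)={}&\E\log2\cosh(b_1\dot H+b_2\tanh\dot H)-b\cdot a+\frac{s^2\psi}2\\
 &+\alpha\,\E\log\bar\Phi\Bigl(sF(\hat H)-\frac{a_2\hat H/q+a_1F(\hat H)/\psi}{\varrho(a)}\Bigr).
\end{align*}

\begin{fact}[\cite{DS,Huang,Shmalo}]\label{fact}
The constants $\alpha,q,\psi$ have the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $q=\E\tanh^2\dot H$, $\psi=\alpha\E F(\hat H)^2$, and
\[
 \Theta:=\E\log2\cosh\dot H-\psi(1-q)=-\frac{\psi(1-q)}2-\alpha\,\E\log\bar\Phi(t(\hat H)).
\]
\item We have $\alpha\,\E[\sech^4\dot H]\,\E[F'(\hat H)^2]<1$.
\item For every $a\in K\setminus\{a_\star\}$, there are $b$ and $s$ with $S(a;b,s)<0$.
\end{enumerate}
\end{fact}

Part~(i) defines the constants~\cite[Proposition~1.3]{DS}. Part~(ii) is the condition for convergence of message passing, which is verified in~\cite{Huang}. Part~(iii) comes from~\cite[Sections~5--6]{Shmalo}. The inequality is stated there as strict outside a star-shaped neighborhood of $a_\star$ and as weak inside it, so we explain why it is strict inside as well.

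Along each ray $a=a_\star+\lambda v$ in that neighborhood, \cite[Lemma~6.1]{Shmalo} considers $S(a;b(a),s(\lambda))$, where $b(a)$ is the optimal $b$ and $s$ is affine. This function and its derivative vanish at $\lambda=0$. Its second derivative is certified to be at most $v^\top(B_1^{-1}-B_0^{-1})v$, where, with $f=(\dot H,\tanh\dot H)$,
\[
 B_0=\E\bigl[ff^\top\sech^2(b(a)\cdot f)\bigr],\qquad
 B_1\succeq\E\Bigl[ff^\top\max_{b\in U}\sech^2(b\cdot f)\Bigr],
\]
and $U$ is a rectangle containing $b(a)$ in its interior. Since $a\ne0$, we have $b(a)\ne0$. Shrinking $b(a)$ slightly shows that the maximum strictly exceeds $\sech^2(b(a)\cdot f)$ almost surely. Hence $B_1\succ B_0$, the second derivative is negative, and the function is negative for $\lambda>0$.

\subsection{Truncated Gaussians and the source model}

Recall that $1-\cE'(t)=\operatorname{Var}(Z\mid Z\ge t)\in(0,1)$ and that $\cE''$ is bounded. In particular, $F$ and $F'$ are Lipschitz. The conditional density of $Z$ given $Z\ge t$ is at most $C(1+|t|)$, so the conditional variance is at least $c/(1+t^2)$. Therefore
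\begin{equation}\label{eq:edge}
 \ell'(y)\le-\frac c{1+y^2},\qquad \sup_zL_y(z)\le C(1+|y|).
\end{equation}
For the second bound, write $t=t(y)$ and note that the supremum is attained at $z=\ell(y)$. It equals $e^{\cE(t)^2/2-t\cE(t)}/\bar\Phi(t)$, which is bounded for $t\le0$. It also equals $\cE(t)/\varphi(\ell(y))$, and $|\ell(y)|\le1$ for $t\ge0$.

\begin{lemma}\label{lem:subcritical}
If $p$ and $\alpha'-\alpha$ are sufficiently small positive constants, then $\Mod$ is well defined and subcritical.
\end{lemma}

\begin{proof}
By~\eqref{eq:edge}, the probability of a real label given $z$ is at most $Cp\le1/2$. The likelihood ratio of $(Z,Y)$ against the product law is $L_y(z)$ at a real label and at most $2$ at the blank label. Since $\E L_y(Z)^2\le C(1+|y|)$, the $\chi^2$-divergence is finite.

At a real label, $\E[Z\mid y]=0$ and $\E[Z^2-1\mid y]=-\cE'(t(y))=(1-q)F'(y)$. Because $Z$ and $Z^2-1$ have mean zero, the corresponding values at the blank label are $0$ and $-p(1-q)\E F'(\hat H)/(1-p)$. Since $\E\sech^2\dot H=1-q$, the left side of~\eqref{eq:KS} equals
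\[
 \alpha'\,\E[\sech^4\dot H]\Bigl(\E F'(\hat H)^2+\frac p{1-p}\bigl(\E F'(\hat H)\bigr)^2\Bigr).
\]
Now apply Fact~\ref{fact}(ii).
\end{proof}

\subsection{Typical fields}

Let $\cT_\tau$ be the set of fields $H$ for which the empirical laws of $\dot h$ and $\hat h$ are within $W_2$-distance $\tau$ of $N(0,\psi)$ and $N(0,q)$. On $\cT_\tau$, the empirical average of a continuous function of at most quadratic growth approaches its Gaussian mean uniformly as $\tau\to0$. The error is $O(\tau)$ if the derivative of the function grows at most linearly. By Gaussian integration by parts,
\begin{equation}\label{eq:moments}
 \frac1N\bigl(\|m\|^2,\ \|n\|^2,\ \ip{\dot h}m,\ \ip{\hat h}n\bigr)=\bigl(q,\ \psi,\ \psi(1-q),\ qd\bigr)+O(\tau)\qquad\text{on }\cT_\tau.
\end{equation}

\subsection{Reverse hypercontractivity}

On a product probability space, let $T_rf$ be the conditional expectation of $f$ after each coordinate is resampled independently with probability $r\in(0,1)$.

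\begin{lemma}\label{lem:rhc}
If $0\le f\le1$ and $\E f\ge e^{-\zeta N}$, then $T_rf\ge e^{-4\zeta N/r}$ with probability at least $1-e^{-\zeta N}$.
\end{lemma}

\begin{proof}
Mossel, Oleszkiewicz, and Sen~\cite{MOS} prove that $\|T_rf\|_{p_1}\ge\|f\|_{p_2}$ for positive $f$ whenever $p_1<p_2<1$ and $1-r\le(1-p_2)/(1-p_1)$. The extension from finite spaces and positive functions follows by martingale approximation and Fatou's lemma. Taking $p_2=-p_1=r/2$ gives $\E(T_rf)^{-r/2}\le1/\E f^{r/2}\le e^{\zeta N}$. Markov's inequality finishes the proof.
\end{proof}

\section{Comparing the Gaussian law with the TAP-planted law}\label{sec:plant}

The goal of this section is the following comparison.

\begin{proposition}\label{prop:plant}
For every $\tau>0$ there are $\eta,c>0$ such that, with $Q$-probability at least $1-e^{-cN}$, we have $\|A\|_\op\le3$ and
\[
 \int\1\bigl\{H\in\cT_\tau,\ \|R_A(H)\|\le\tau\sqrt N\bigr\}\,\frac{dQ_H}{dQ}(A)\,\gamma(dH)\ge e^{-\tau N}.
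\]
\end{proposition}

We find one approximate TAP solution and integrate over a neighborhood of it. The normalizing constant in~\eqref{eq:QH} and the Jacobian of $R_A$ contribute exponential factors that cancel.

\subsection{An approximate TAP solution}

\begin{lemma}\label{lem:amp}
For every $\tau>0$ there is $c>0$ such that, with probability at least $1-e^{-cN}$, we have $\|A\|_\op\le3$ and some $H\in\cT_\tau$ satisfies $\|R_A(H)\|\le\tau\sqrt N$.
\end{lemma}

\begin{proof}
As in~\cite{Bolthausen,DS}, start from $m^0=\sqrt q\,\1$ and $n^{-1}=0$, and iterate
\[
 \hat h^k=Am^k-(1-q)n^{k-1},\quad n^k=F(\hat h^k),\quad
 \dot h^{k+1}=A^\top n^k-dm^k,\quad m^{k+1}=\tanh\dot h^{k+1}.
\]
By state evolution~\cite{BM}, for each fixed $k$ the empirical laws of the fields converge in $W_2$ to $N(0,\psi)$ and $N(0,q)$. Moreover, the limits $q_k$ of $\ip{m^k}{m^{k+1}}/N$ satisfy $q_0=0$ and $q_{k+1}=f(q_k)$. Here $f(r)=\E\tanh\dot H\tanh\dot H'$, where $\dot H,\dot H'$ are jointly Gaussian copies with covariance $\alpha\E F(\hat H)F(\hat H')$, and $\hat H,\hat H'$ have covariance $r$.

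The Hermite expansion shows that $f$ is increasing and convex on $[0,q]$. We have $f(q)=q$, and $f'(q)<1$ by Fact~\ref{fact}(ii). Hence $0\le q-q_k\le qf'(q)^k$, so successive iterates become arbitrarily close in normalized Euclidean distance. At $H=(\dot h^{k+1},\hat h^k)$, the residual is
\[
 \bigl(d(m^{k+1}-m^k),\ (1-q)(n^k-n^{k-1})-A(m^{k+1}-m^k)\bigr).
\]
For large $k$, it follows that with probability at least $1/2$ some $H\in\cT_\tau$ has $\|R_A(H)\|\le\tau\sqrt N/2$.

Changing $A$ by $r$ in Frobenius norm changes this residual by at most $Cr\sqrt N$. By Gaussian isoperimetry, $A$ is within distance $r=\tau/(2C)$ of the preceding event with probability at least $1-e^{-Nr^2/2}$. The operator-norm bound is standard, since $1+\sqrt\alpha<3$.
\end{proof}

\subsection{The normalizing constant}

For fixed $(\dot\mu,\hat\mu)\in\R^N\times\R^M$, add independent $N(0,\eta^2I)$ noise to $(A^\top\hat\mu,A\dot\mu)$. The result is a centered Gaussian vector with covariance
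\begin{equation}\label{eq:Sigma}
 \Sigma=\begin{pmatrix}\dot\sigma^2I_N&\dot\mu\hat\mu^\top/N\\ \hat\mu\dot\mu^\top/N&\hat\sigma^2I_M\end{pmatrix},\qquad
 \dot\sigma^2=\eta^2+\frac{\|\hat\mu\|^2}N,\quad \hat\sigma^2=\eta^2+\frac{\|\dot\mu\|^2}N.
\end{equation}
We have $\Sigma\succeq\eta^2I$ and
\begin{equation}\label{eq:detSigma}
 \frac{\eta^4}{\dot\sigma^2\hat\sigma^2}\le\frac{\det\Sigma}{\dot\sigma^{2N}\hat\sigma^{2M}}\le1.
\end{equation}

\begin{lemma}\label{lem:norm}
For small $\tau$, $0<\eta\le\tau$, and $H\in\cT_\tau$, the density $\gamma(H)$ satisfies
\[
 \log\frac{\gamma(H)}{Z_\eta(H)}\ge N\bigl(d(1-q)-C\tau\bigr).
\]
\end{lemma}

\begin{proof}
Take $(\dot\mu,\hat\mu)=(m,n)$. Then $Z_\eta(H)$ is the $N(0,\Sigma)$ density at $z=(\dot h+dm,\hat h+(1-q)n)$. Put $\xi=(\dot h/\psi,\hat h/q)$. By~\eqref{eq:moments}, both $\ip z\xi$ and $\xi^\top\Sigma\xi$ equal $N+M+2Nd(1-q)+O(\tau N)$. Hence
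\[
 z^\top\Sigma^{-1}z\ge2\ip z\xi-\xi^\top\Sigma\xi=N+M+2Nd(1-q)+O(\tau N).
\]
By~\eqref{eq:detSigma}, $\log\det\Sigma=N\log\psi+M\log q+O(\tau N)$. Finally, $\|\dot h\|^2/\psi+\|\hat h\|^2/q=N+M+O(\tau N)$. Comparing the two Gaussian densities proves the claim.
\end{proof}

\subsection{The Jacobian}

Let $J=J(A,H)$ be the derivative of $R_A$ at $H$. With $\dot D=\diag(\sech^2\dot h)$ and $\hat D=\diag(F'(\hat h))$, it acts on $v=(\dot v,\hat v)$ by
\[
 Jv=\bigl(\dot v+d\dot D\dot v-A^\top\hat D\hat v,\ \ \hat v+(1-q)\hat D\hat v-A\dot D\dot v\bigr).
\]
For $0<\vartheta\le1$, set $\cD(A,H)=\frac12\log\det(J^\top J+\vartheta^2I)$. The Gaussian law $N(0,(J^\top J+\vartheta^2I)^{-1})$ has density
\begin{equation}\label{eq:vdens}
 e^{\cD(A,H)}\,\varphi_1(Jv)\,e^{-\vartheta^2\|v\|^2/2}.
\end{equation}

\begin{lemma}\label{lem:det}
For every $\zeta>0$ there are $\vartheta,\tau,c>0$ such that, with probability at least $1-e^{-cN}$, all $H\in\cT_\tau$ satisfy $\cD(A,H)\le N(d(1-q)+\zeta)$.
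\end{lemma}

\begin{proof}
We first fix $H\in\cT_\tau$ and bound the mean of $\cD$ by an entropy inequality. By Fact~\ref{fact}(ii), the linear system
\[
 \dot s=1+\hat s\,\alpha\E F'(\hat H)^2,\qquad \hat s=1+\dot s\,\E\sech^4\dot H
\]
has a positive solution. Let $\pi$ be the density of $N(0,\dot sI_N)\otimes N(0,\hat sI_M)$. Draw $v\sim\pi$. Then draw $A$ with density $\varphi_1(Jv)/Z(v)$ with respect to $Q$, where $Z(v)=\E_Q\varphi_1(Jv)$. Denote this joint law by $P$.

Compare $P$ with the joint law in which $A\sim Q$ and $v$ has density~\eqref{eq:vdens}. Nonnegativity of relative entropy gives
\begin{equation}\label{eq:KL}
 \E_P\cD(A,H)\le\E_\pi\log\frac{\pi(v)}{Z(v)}+C\vartheta^2N.
\end{equation}

To evaluate the right side, use~\eqref{eq:Sigma} with $\eta=1$ and $(\dot\mu,\hat\mu)=(\dot D\dot v,\hat D\hat v)$. Then $Z(v)$ is the $N(0,\Sigma)$ density at $z=(\dot v+d\dot\mu,\hat v+(1-q)\hat\mu)$. With $\pi$-probability $1-o(1)$, uniformly in $H$, the identities
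\[
 \dot\sigma^2=\dot s,\quad\hat\sigma^2=\hat s,\quad
 \frac{\|\dot v\|^2}N=\dot s,\quad\frac{\|\hat v\|^2}M=\hat s,\quad
 \frac{\ip{\dot\mu}{\dot v}}N=(1-q)\dot s,\quad\frac{\ip{\hat\mu}{\hat v}}N=d\hat s
\]
hold up to errors $O(\tau)$. On this event, $\xi=(\dot v/\dot s,\hat v/\hat s)$ satisfies $\Sigma\xi=z+O(\tau\sqrt N)$. Since $\Sigma\succeq I$,
\[
 z^\top\Sigma^{-1}z=\ip z\xi+O(\tau N)=N+M+2Nd(1-q)+O(\tau N).
\]
Thus $\log(\pi(v)/Z(v))\le N(d(1-q)+C\tau)$ on this event. For every $v$, we have $\log(\varphi_1(0)/Z(v))\le C\|v\|^2$ by~\eqref{eq:detSigma}, so the complementary event contributes $o(N)$ to~\eqref{eq:KL}.

We next pass from $P$ to $Q$. The last bound also shows that the conditional law of $A$ given $v$ has relative entropy at most $C\|v\|^2$ with respect to $Q$. By Talagrand's inequality $W_2^2\le(2/N)\operatorname{Ent}$ for $Q$~\cite{Talagrand}, the matrix marginal of $P$ is within $W_2$-distance $C$ of $Q$ in Frobenius norm.

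The function $s\mapsto\frac12\log(s^2+\vartheta^2)$ is $1/\vartheta$-Lipschitz. Mirsky's inequality for singular values therefore shows that $\cD$ is $C\sqrt N/\vartheta$-Lipschitz in $J$, and hence in $A$, for the Frobenius norm. Consequently,
\[
 \E_Q\cD(A,H)\le N\bigl(d(1-q)+C\tau+C\vartheta^2\bigr)+o(N).
\]
Choose $\tau$ and $\vartheta$ so that the total error is at most $\zeta N/3$.

Gaussian concentration bounds the probability of a further deviation of $\zeta N/3$ by $e^{-c\vartheta^2\zeta^2N^2}$. On $\{\|A\|_\op\le3\}$, the function $\cD$ is also $C\sqrt N/\vartheta$-Lipschitz in $H$. The set $\cT_\tau$ has a net of mesh $c\vartheta\zeta\sqrt N$ with $e^{C(\vartheta,\zeta)N}$ points. A union bound over this net completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plant}]
Set $\zeta=\tau/4$, and take $\vartheta$ and $\tau_0\le\tau$ from Lemma~\ref{lem:det}. Decrease $\tau_0$ so that the error in Lemma~\ref{lem:norm} is at most $\zeta N$. Choose $\eta$ to be a sufficiently small multiple of $\min\{\vartheta^2\zeta,\vartheta\tau_0\}$.

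Outside an exponentially unlikely event, the conclusion of Lemma~\ref{lem:det} holds, $\|A\|_\op\le3$, and Lemma~\ref{lem:amp} provides $H_0\in\cT_{\tau_0/2}$ with $\|R_A(H_0)\|\le\eta^2\sqrt N$. Fix such a matrix, and put $J=J(A,H_0)$.

Let $v$ have density~\eqref{eq:vdens} at $H_0$. Its coordinates have variance at most $\vartheta^{-2}$, and $\E\|Jv\|^2\le N+M$. Hence the set $U$ on which
\[
 \|v\|^2\le CN/\vartheta^2,\qquad\|v\|_4^4\le CN/\vartheta^4,\qquad\|Jv\|^2\le CN
\]
has probability at least $1/2$. For $v\in U$, the point $H=H_0+\eta v$ lies in $\cT_{\tau_0}$. Since $\tanh''$ and $F''$ are bounded, Taylor's theorem gives
\[
 \|\eta^{-1}R_A(H)-Jv\|\le\eta\sqrt N+C\eta\|v\|_4^2\le C\eta\vartheta^{-2}\sqrt N.
\]
Thus $\|R_A(H)\|\le\tau\sqrt N$ and $\varphi_1(\eta^{-1}R_A(H))\ge e^{-\zeta N}\varphi_1(Jv)$. Changing variables and using~\eqref{eq:vdens},
\[
 \int_{H_0+\eta U}\varphi_\eta(R_A(H))\,dH\ge e^{-\zeta N}\int_U\varphi_1(Jv)\,dv
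 \ge\tfrac12e^{-\zeta N-\cD(A,H_0)}\ge\tfrac12e^{-N(d(1-q)+2\zeta)}.
\]
On the domain of integration, Lemma~\ref{lem:norm} gives $\gamma(H)/Z_\eta(H)\ge e^{N(d(1-q)-\zeta)}$. The integral in the proposition is therefore at least $\frac12e^{-3\zeta N}\ge e^{-\tau N}$.
\end{proof}

\section{Solutions at capacity}\label{sec:typical}

For a sign vector $x$, let $a(x)=(\ip{\dot h}x,\ip mx)/N$. A vector with independent coordinates of means $m_j$ has $a(x)\approx a_\star$. We show that every solution has approximately these overlaps, so that the solver has no other choice.

\begin{lemma}\label{lem:typical}
For every $\tau>0$ there are $c,\tau_1>0$ such that, for all $\eta>0$ and $H\in\cT_{\tau_1}$,
\[
 Q_H\bigl(\|R_A(H)\|\le\tau_1\sqrt N\text{ and some solution $x$ has }\|a(x)-a_\star\|>\tau\bigr)\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
By the formula for the support function of $K$, every $a(x)$ is within $C\tau_1$ of $K$. By compactness of $\{a\in K:\|a-a_\star\|\ge\tau/2\}$, it suffices to prove a local bound. Namely, for each $a\in K\setminus\{a_\star\}$, we find $r>0$ such that, for $\tau_1\le r$, solutions with $\|a(x)-a\|\le r$ are exponentially unlikely on the residual event.

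Choose $b,s$ from Fact~\ref{fact}(iii). The number of sign vectors with $\|a(x)-a\|\le r$ is at most
\begin{equation}\label{eq:count}
 \exp\Bigl(\sum_j\log2\cosh(b_1\dot h_j+b_2m_j)-Nb\cdot a+N\|b\|r\Bigr).
\end{equation}
Fix one of them, put $x^\perp=P_m^\perp x$, and decompose
\[
 Ax=\frac{\ip xm}{\|m\|^2}Am+\frac{\ip{A^\top n}{x^\perp}}{\|n\|^2}\,n+P_n^\perp Ax^\perp.
\]
On the residual event, \eqref{eq:moments} shows that the sum of the first two terms is $V+O(r\sqrt N)$, where
\[
 V=\frac{a_2}q\bigl(\hat h+(1-q)n\bigr)+\Bigl(\frac{a_1}\psi-\frac{a_2(1-q)}q\Bigr)n=\frac{a_2}q\hat h+\frac{a_1}\psi n.
\]
By~\eqref{eq:block}, the third term has the law of $(\varrho+O(r))P_n^\perp\xi$, where $\varrho=\varrho(a)$ and $\xi\sim N(0,I_M)$. Hence the probability that the residual event holds and $Ax\ge0$ is at most
\[
 \Pp\bigl(\|(V/\varrho+P_n^\perp\xi)_-\|\le Cr\sqrt N\bigr).
\]

The component $P_n\xi$ is independent of $P_n^\perp\xi$. It lies within distance $1$ of $sn$ with probability at least $\exp(-s^2\|n\|^2/2-o(N))$. For any $\lambda>0$, the last display is therefore at most
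\begin{align*}
 &e^{s^2\|n\|^2/2+o(N)}\;\Pp\bigl(\|(V/\varrho-sn+\xi)_-\|\le2Cr\sqrt N\bigr)\\
 &\qquad\le e^{s^2\|n\|^2/2+4C^2\lambda r^2N+o(N)}\prod_i\E\exp\bigl(-\lambda(V_i/\varrho-sn_i+Z)_-^2\bigr).
\end{align*}
The function $z\mapsto\log\E e^{-\lambda(z+Z)_-^2}$ is continuous and has at most quadratic growth. It decreases to $\log\bar\Phi(-z)$ as $\lambda\to\infty$.

Multiply this bound by~\eqref{eq:count}. Taking first $\lambda$ large and then $r$ small makes the resulting exponent at most $NS(a;b,s)/2<0$. A union bound over the sign vectors proves the local claim.
\end{proof}

Call a triple $(A,H,x)$ \emph{$\tau$-good} if
\[
 H\in\cT_\tau,\quad\|A\|_\op\le3,\quad\|R_A(H)\|\le\tau\sqrt N,\quad Ax\ge0,\quad\|a(x)-a_\star\|\le\tau.
\]
For a solver $\cA$, let $\cA(x\mid A)$ be the probability that it outputs $x$ on input $A$. Define
\[
 \Gamma(\dot h,x)=\iint\cA(x\mid A)\,\1\{(A,H,x)\text{ is $\tau$-good}\}\,Q_H(dA)\,\hat\gamma(d\hat h).
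\]

\begin{proposition}\label{prop:mass}
For every $\tau>0$ there are $\eta,\delta'>0$ with the following property. If $\cA$ finds a solution under $Q$ with probability at least $e^{-\delta'N}$, then
\[
 \int\sum_x\Gamma(\dot h,x)\,\dot\gamma(d\dot h)\ge e^{-\tau N}.
\]
\end{proposition}

\begin{proof}
Take $c,\tau_1$ from Lemma~\ref{lem:typical}, and set $\tau_2=\min\{\tau_1,c/4,\tau/4\}$. Proposition~\ref{prop:plant}, applied with $\tau_2$, gives $\eta$ and an exceptional probability $e^{-c'N}$. Let $\delta'=\min\{\tau_2,c'/2\}$.

Draw $H\sim\gamma$, then $A\sim Q_H$, and then $x$ from the solver. By Fubini's theorem, the first four conditions of goodness hold at tolerance $\tau_2$ with probability at least
\[
 e^{-\tau_2N}\bigl(e^{-\delta'N}-e^{-c'N}\bigr)\ge\tfrac12e^{-2\tau_2N}.
\]
By Lemma~\ref{lem:typical}, imposing the fifth condition at tolerance $\tau$ removes at most $e^{-cN}\le e^{-4\tau_2N}$ from this probability.
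\end{proof}

\section{Embedding the single-index model}\label{sec:embed}

We now analyze Step~3 of Algorithm~\ref{alg}. The hidden direction only needs to be close to the direction of $x-m$. This tolerance is what allows the resampling in Step~2.

\begin{proposition}\label{prop:embed}
Let $\sigma$ be small, $\tau\le\sigma^2$, and $\eta>0$. Fix $\dot h$, a sign vector $x$, and a unit vector $u$ such that
\begin{equation}\label{eq:close}
 \|u-\bar u\|\le\sigma^2,\qquad\text{where }\bar u=\frac{x-m}{\sqrt{(1-q)N}}.
\end{equation}
Run Step~3 on $M$ independent labeled rows with hidden direction $u$. Then the solver returns $x$ with probability at least $e^{N(\Theta-C\sqrt\sigma)}\,\Gamma(\dot h,x)$.
\end{proposition}

\begin{proof}
On $\cT_\tau$, the density of $\hat h=y-\sqrt\sigma\,\1$ with respect to $\hat\gamma$ is at least $e^{-C\sqrt\sigma N}$. It therefore suffices to show that, given $H$, the density of the constructed matrix with respect to $Q_H$ is at least $e^{N(\Theta-C\sqrt\sigma)}$ at every $A$ for which $(A,H,x)$ is $\tau$-good.

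\medskip\noindent\textbf{The density.}
Put $\rho=\sqrt{1-\sigma^2}$ and, for $z\in\R^M$,
\[
 L(z)=\prod_iL_{y_i}(z_i),\qquad\widetilde L(z)=\E L(\rho z+\sigma\xi),\qquad\xi\sim N(0,I_M).
\]
By reversibility of Gaussian noise, $B$ has density $\widetilde L(\sqrt NBu)$ with respect to $Q$. If $B$ had law $Q$, then the constructed matrix would have law $Q_H$ by~\eqref{eq:block}, and it would be independent of $B-P_n^\perp BP_m^\perp$. The required density at $A$ is therefore $\E\widetilde L(z)$, where
\[
 z=\sqrt N\,P_n^\perp AP_m^\perp u+\sqrt N\,\bigl(B'-P_n^\perp B'P_m^\perp\bigr)u
\]
and the expectation is over $B'\sim Q$.

\medskip\noindent\textbf{Locating $z$.}
By goodness and~\eqref{eq:moments}, both $\ip{\bar u}m$ and $\ip{\bar u}{\dot h}$ are $O(\tau\sqrt N)$. The residual bound then gives
\begin{equation}\label{eq:orth}
 \ip{A\bar u}n=\ip{\bar u}{\dot h+dm}+O(\tau\sqrt N)=O(\tau\sqrt N).
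\end{equation}
Thus $\|P_mu\|\le C\sigma^2$, and the first term of $z$ equals $\sqrt NA\bar u+O(\sigma^2\sqrt N)$. The second term equals $\sqrt N(B'P_mu+P_nB'P_m^\perp u)$, whose expected squared norm is at most $M\|P_mu\|^2+1$.

Define
\[
 z^\circ=\frac{Ax-\hat h-(1-q)n}{\sqrt{1-q}}=\sqrt NA\bar u+O(\tau\sqrt N).
\]
Since $\|z^\circ\|\le C\sqrt N$ and $1-\rho\le\sigma^2$, with probability at least $1/2$ over $B'$ we have
\begin{equation}\label{eq:Delta}
 \|\Delta\|\le C\sigma\sqrt N,\qquad\text{where }\Delta=(z^\circ-\rho z)/\sigma.
\end{equation}

\medskip\noindent\textbf{The hard constraints.}
We have $z_i^\circ=(Ax)_i/\sqrt{1-q}+\ell(\hat h_i)\ge\ell(\hat h_i)$. Since $y_i=\hat h_i+\sqrt\sigma$, the bound~\eqref{eq:edge} gives
\[
 z_i^\circ-\ell(y_i)\ge r_i:=\frac{c\sqrt\sigma}{1+\hat h_i^2}.
\]
In the integral defining $\widetilde L(z)$, substitute $\xi=v+\Delta$, so that $\rho z+\sigma\xi=z^\circ+\sigma v$. Restrict to the box $|v_i|\le r_i/\sigma$. On this box, every indicator in~\eqref{eq:L} equals one. The integrand is therefore $L(z^\circ)e^{-\|\Delta\|^2/2}$ times the standard Gaussian density of $v$ times the exponential of a linear function of $v$. The box is symmetric, so Jensen's inequality gives
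\[
 \widetilde L(z)\ge L(z^\circ)\,e^{-\|\Delta\|^2/2}\prod_i\Pp(|Z|\le r_i/\sigma).
\]
Now use~\eqref{eq:Delta}, the bound $\|\hat h\|^2\le CN$, and the inequality $\Pp(|Z|\le r)\ge e^{-C/r}$, valid for all $r>0$. We obtain $\widetilde L(z)\ge L(z^\circ)e^{-C\sqrt\sigma N}$.

\medskip\noindent\textbf{The exponent.}
Replacing $y$ by $\hat h$ in the smooth factors of~\eqref{eq:L} changes $\log L(z^\circ)$ by $O(\sqrt\sigma N)$. Since $\cE(t(\hat h))=\sqrt{1-q}\,n$,
\[
 \log L(z^\circ)=-\sqrt{1-q}\,\ip{z^\circ}n-\frac{1-q}2\|n\|^2-\sum_i\log\bar\Phi(t(\hat h_i))+O(\sqrt\sigma N).
\]
The first term is $O(\tau N)$ by~\eqref{eq:orth}. By Fact~\ref{fact}(i), the next two terms sum to $N\Theta+O(\tau N)$. This proves the required density bound.
\end{proof}

Let $\nu$ be the prior law of $(w,x^\circ)$ in $\Mod$. It is a product law over the $N$ coordinates. The next corollary shows that the factor $e^{N\Theta}$ in Proposition~\ref{prop:embed} pays for the prior probability of the hidden vector.

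\begin{corollary}\label{cor:prior}
\end{corollary}
\noindent\emph{In the setting of Proposition~\ref{prop:mass} with $\tau$ small, the function $f=\min\{1,e^{N\Theta}\Gamma\}$ satisfies $\E_\nu f\ge e^{-C\tau^{1/6}N}$.}

\begin{proof}
Suppose that $\Gamma(\dot h,x)>0$. Then $\|x-m\|^2=N(1-q+O(\tau))$, so $\|\bar u\|=1+O(\tau)$. Apply Proposition~\ref{prop:embed} with $u=\bar u/\|\bar u\|$ and $\sigma=\tau^{1/3}$. Since a probability is at most one, $e^{N\Theta}\Gamma\le e^{C\tau^{1/6}N}$. Hence $f\ge e^{N(\Theta-C\tau^{1/6})}\Gamma$.

At the same points, the prior probability of $x$ given $\dot h$ is
\[
 \exp\Bigl(\ip{\dot h}x-\sum_j\log2\cosh\dot h_j\Bigr)=e^{-N(\Theta+O(\tau))},
\]
by the definition of $\Theta$. Multiply these two estimates, sum over $x$, integrate over $\dot h$, and apply Proposition~\ref{prop:mass}.
\end{proof}

\section{Closing the reduction}\label{sec:close}

Fix a small $\sigma>0$ and set $\tau=\sigma^{66}$. Take $\eta$ and $\delta'$ from Proposition~\ref{prop:mass}.

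\subsection{From approximate to exact solvers}

Suppose that we have a $\delta$-solver at a density of at least $\alpha_\star-\delta$. Given $A\sim Q$, choose a set $E$ uniformly among the subsets of $[M]$ of size at most $3\delta N$. Negate the rows in $E$. Delete rows or add fresh ones to match the density of the solver, and run it.

The matrix with negated rows is Gaussian and independent of $E$. With probability at least $e^{-\delta N}$, the answer violates at most $3\delta N$ of its $M$ rows. If the violated set is exactly $E$, then the answer solves $A$. We thus obtain an exact solver $\cA$ with success probability at least
\[
 e^{-\delta N}\Big/\sum_{k\le3\delta N}\binom Mk,
\]
which is at least $e^{-\delta'N}$ for sufficiently small $\delta$. We use this solver in Algorithm~\ref{alg}.

\subsection{Success on almost every instance}

By~\eqref{eq:edge}, there is a constant $C_1\ge1$ such that the law of a labeled row is at most $C_1\omega$ for every hidden direction. Set
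\[
 r=\sigma^{1/4},\qquad r'=\frac{C_1r}{1-r+C_1r}.
\]

\begin{lemma}\label{lem:trial}
With probability $1-o(1)$ over $(w,x^\circ)$ and the $M$ labeled rows, Algorithm~\ref{alg} outputs $x^\circ$ with conditional probability at least $e^{-C\sigma^{1/4}N}$.
\end{lemma}

\begin{proof}
We first omit Step~1 and average over the rows. For the analysis, extend Step~2 by defining a sign vector $x$. Let $x_j=x_j^\circ$ for $j\notin I$, and draw $x_j$ with mean $\tanh\dot h_j$ for $j\in I$. Then $(\dot h,x)$ is obtained from $(w,x^\circ)$ by resampling at rate $\sigma^5$ under $\nu$.

Since $\tau^{1/6}=\sigma^{11}$, Corollary~\ref{cor:prior} and Lemma~\ref{lem:rhc} show that, with probability $1-o(1)$ over $(w,x^\circ)$,
\[
 \E\bigl[f(\dot h,x)\mid w,x^\circ\bigr]\ge e^{-C\sigma^6N}.
\]
Fix such a pair. The event $|I|>2\sigma^5N$ has probability at most $e^{-\sigma^5N/3}$, so discarding it loses at most half of this lower bound.

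Suppose that $|I|\le2\sigma^5N$ and $f(\dot h,x)>0$. Then $x^\circ-\tanh w$ and $x-m$ are at distance at most $C\sigma^{5/2}\sqrt N$, and $\|\bar u\|=1+O(\tau)$. Hence the hidden direction $u$ satisfies~\eqref{eq:close}. By Proposition~\ref{prop:embed}, the solver returns $x$ with probability at least $e^{-C\sqrt\sigma N}f(\dot h,x)$. Step~4 then turns $x$ into $x^\circ$ with probability $2^{-|I|}$. Altogether, Steps~2--4 succeed with probability at least $e^{-C\sqrt\sigma N}$.

Now let $f_1$ be the success probability of Steps~2--4 as a function of the $M$ rows. For our fixed pair $(w,x^\circ)$, these rows are i.i.d. Lemma~\ref{lem:rhc} gives $T_rf_1\ge e^{-C\sigma^{1/4}N}$ with probability $1-o(1)$ over the rows.

The algorithm cannot implement $T_r$, because it cannot sample labeled rows. However, the one-row kernel of $T_r$ is at most $1-r+C_1r$ times the one-row kernel of Step~1, by our choice of $r'$. The full trial therefore succeeds with probability at least $(1+C_1r)^{-M}T_rf_1\ge e^{-C\sigma^{1/4}N}$.
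\end{proof}

\subsection{Selecting the hidden vector}

For a candidate $x'\in\{\pm1\}^N$, let $u'$ be the unit vector in the direction of $x'-\tanh w$. A labeled row $(g,y)$ \emph{rejects} $x'$ if $\ip g{u'}<\ell(y)$. By~\eqref{eq:L}, no labeled row rejects $x^\circ$.

\begin{lemma}\label{lem:reject}
If $x'$ differs from $x^\circ$ in $k\ge1$ coordinates, then a fresh labeled row rejects $x'$ with probability at least $c\sqrt{k/N}$.
\end{lemma}

\begin{proof}
At each of the $k$ coordinates, $x_j^\circ-\tanh w_j$ and $x_j'-\tanh w_j$ have opposite signs, and their absolute values sum to $2$. Both centered vectors have norm at most $2\sqrt N$. Hence $\|u-u'\|^2\ge k/N$, and the angle $\theta$ between $u$ and $u'$ is at least $\sqrt{k/N}$.

Write $\ip g{u'}=z\cos\theta+Z'\sin\theta$, where $z=\ip gu$ and $Z'$ is an independent standard Gaussian. For $|y|\le1$, the value $\ell(y)$ is bounded, and the density of $z$ is bounded below on $[\ell(y),\ell(y)+1]$. For small $\theta$, the row therefore rejects whenever $|y|\le1$, $z\le\ell(y)+\theta$, and $Z'\le-C$. This event has probability at least $c\theta$. On any interval $[\theta_0,\pi]$ with $\theta_0>0$, the rejection probability is positive and continuous in $\theta$, so it is bounded below.
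\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Subcriticality is Lemma~\ref{lem:subcritical}. Put $\beta_0=(\alpha'-\alpha)/2$. With high probability, there are at least $M+\lceil\beta_0N\rceil$ labeled rows. If there are fewer, report failure.

Use the first $M$ labeled rows to run $\lceil Ne^{C\sigma^{1/4}N}\rceil$ independent trials, with $C$ as in Lemma~\ref{lem:trial}. The resulting list contains $x^\circ$ with probability $1-o(1)$. Output a member of the list that is rejected by none of the next $\lceil\beta_0N\rceil$ labeled rows, and report failure if there is none. For small $\sigma$, the total cost is at most $e^{\varepsilon N}$.

Given $(w,x^\circ)$, the test rows are independent of the list. By Lemma~\ref{lem:reject}, a candidate at distance $k$ survives with probability at most $e^{-c\beta_0\sqrt{kN}}$. Choose a constant $k_0>0$ such that
\[
 k\log(eN/k)\le\tfrac12c\beta_0\sqrt{kN}\qquad\text{for }1\le k\le k_0N.
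\]
A union bound over all sign vectors at these distances shows that none survives, with high probability. Each candidate at a larger distance survives with probability at most $e^{-c\beta_0\sqrt{k_0}N}$. For small $\sigma$, a union bound over the list excludes these as well. Thus the output is $x^\circ$ with high probability.

In the null version, each test row rejects a given candidate with the fixed positive probability $\Pp(Z<\ell(\hat H))$. For small $\sigma$, the whole list is rejected with high probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $c$ be the constant in Conjecture~\ref{conj} for $\Mod$. Apply Theorem~\ref{thm:reduction} with $\varepsilon=c/3$, and decrease $\delta$ so that $\delta\le c/3$. Suppose that an algorithm running in time $e^{\delta N}$ is a $\delta$-solver for infinitely many $N$. Then the reduction runs in time at most $e^{cN}$ and recovers $x^\circ$ with probability tending to one along these $N$. This contradicts the conjecture. The existence of solutions for $\alpha<\alpha_\star$ is the capacity lower bound~\cite{DS,NS,Shmalo}.
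\end{proof}

\appendix
\section{The low-degree bound}\label{app:lowdeg}

The argument adapts the overlap calculations of~\cite{KWB,BKW,DPLB}.

\begin{proof}[Proof of Proposition~\ref{prop:lowdeg}]
Let $h_k$ be the orthonormal Hermite polynomials, and define
\[
 \lambda_k=\E\bigl[\E[h_k(Z)\mid Y]^2\bigr],\qquad\Lambda(z)=\sum_{k\ge0}\lambda_kz^k,\qquad v=\frac{\E\sech^4W}{(\E\sech^2W)^2}.
\]
Subcriticality says that $\lambda_0=1$, $\lambda_1=0$, $\Lambda(1)<\infty$, and $\beta\lambda_2<1/(2v)$. Draw two hidden directions $u,u'$ independently given $w$, and let $\rho=\ip u{u'}$. Expanding the likelihood ratio of each sample in Hermite polynomials gives
\[
 \E_{\rm null}(\mathbb L^{\le D})^2=\E\bigl[\Lambda(\rho)^{\lfloor\beta N\rfloor}\bigr]_{\le D},
\]
where the subscript truncates the power series in $\rho$ at degree $D$.

The inner product of the two centered sign vectors is a sum of $N$ i.i.d.\ bounded centered variables of variance $\E\sech^4W$. Their squared norms, divided by $N$, concentrate exponentially around $\E\sech^2W$. Fix $b\in(\beta\lambda_2,1/(2v))$. By Bernstein's inequality, there is $r\in(0,1)$ such that
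\[
 \Pp(|\rho|\ge z)\le3e^{-bNz^2}\qquad(0\le z\le r).
\]
Decrease $r$ so that $a:=\beta(\lambda_2+r\Lambda(1))<b$. Then $\Lambda(z)^{\lfloor\beta N\rfloor}\le e^{aNz^2}$ for $0\le z\le r$.

The coefficients of the series are nonnegative. Its truncation is therefore at most $e^{aN\rho^2}$ when $|\rho|\le r$, and at most $r^{-D}e^{aNr^2}$ when $r<|\rho|\le1$. Integrating the tail bound gives
\[
 \E_{\rm null}(\mathbb L^{\le D})^2\le1+\frac{3a}{b-a}+3r^{-D}e^{-(b-a)Nr^2}.
\]
The right side is bounded for $D\le(b-a)r^2N/\log(1/r)$.
\end{proof}

\end{document}
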